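\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem{Conjecture}[Definition]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\hM}{\widehat M}
\newcommand{\hS}{\widehat\Sigma}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hess}{Hess}

\title{Cosmological rigidity and the incompleteness of\\ almost every light ray}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a globally hyperbolic spacetime of dimension at least $3$ with compact Cauchy surfaces which obeys the strong energy condition either splits as a product, or almost every one of its null geodesics is incomplete. In particular, the conclusion of Bartnik's splitting conjecture follows from null geodesic completeness alone. We also show that the hypotheses of Hawking's singularity theorem, a statement about timelike geodesics, force almost every null geodesic to be incomplete. The latter result rests on the invariance of the Liouville measure on the space of light rays. The former combines it with a study of limits of light cones in one higher dimension, and of Jang's equation near a possibly degenerate marginally outer trapped surface.

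\vspace{1em}
\noindent\emph{Keywords:} singularity theorems, null geodesic incompleteness, Bartnik's splitting conjecture, marginally outer trapped surface, null foliation

\medskip
\noindent\emph{MSC2020:} 53C50, 53C24, 83C75
\end{abstract}

\tableofcontents

\section{Introduction}

The classical singularity theorems \cite{HE,HP} say little about the fate of light rays. Hawking's theorem bounds the length of timelike curves and makes no statement about null geodesics. Penrose's theorem yields a single incomplete null geodesic. The Hawking--Penrose theorem, which covers spatially closed spacetimes, requires the generic condition and yields a single incomplete causal geodesic of unspecified type. The type matters, since a timelike incomplete spacetime may be null complete \cite{Geroch}.

We call a spacetime \emph{cosmological} if it is globally hyperbolic, has compact Cauchy surfaces and obeys the strong energy condition (SEC): $\Ric(X,X)\ge0$ for all timelike $X$. We say that it \emph{splits} if it is isometric to $(\R\times\Sigma,-dt^2+h)$ with $(\Sigma,h)$ compact and of nonnegative Ricci curvature. Bartnik \cite{Bartnik} proposed that these products are the only obstruction to removing the generic condition.

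\begin{Conjecture}[Bartnik splitting conjecture]
A timelike geodesically complete cosmological spacetime splits.
\end{Conjecture}

This is known under a timelike sectional curvature bound \cite{EG} and under various additional hypotheses, see \cite{Survey}. A proof was announced in \cite{MO}, but later papers \cite{GLO,Minguzzi,Ohanyan,Takahashi} treat the problem as open. Galloway, Ling and Ohanyan \cite{GLO} drew attention to the role of null completeness. They obtained the splitting in three spacetime dimensions assuming both timelike and null completeness, the dominant energy condition (DEC), and that the Cauchy surface is not a sphere or a projective plane. They point out that in general the question is open even when both kinds of completeness are assumed.

We show that null completeness suffices by itself, and that very little of it is needed. Our main result, Theorem \ref{thm:main}, is the following.

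\begin{quote}
\emph{In a cosmological spacetime of dimension at least $3$ which does not split, almost every null geodesic is incomplete.}
\end{quote}

No assumption is made on timelike geodesics, on the spatial topology or on the expansion of a Cauchy surface, and the DEC is not used. The word ``almost'' cannot be removed. Earlier results on null incompleteness in cosmology, such as \cite{AG,GL18}, assume a trapping or convexity condition, restrict the topology, and produce one incomplete geodesic. For statements about all light rays in homogeneous models see \cite{ZZ}.

The first ingredient is Theorem \ref{thm:long}, which needs no spatial compactness. It says that under a lower bound on the timelike Ricci curvature, the Lorentzian distance tends to infinity along almost every complete null geodesic. Hence \emph{under the hypotheses of Hawking's singularity theorem almost every null geodesic is incomplete}. The reason is that a light ray can only gain infinite affine length in finite proper time by being strongly redshifted, and Liouville's theorem leaves too little room for this.

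The second ingredient is Theorem \ref{thm:exceptional}. We regard graphs of distance functions as light cones in $M\times\R$ and take limits, in the spirit of the horospheres of Galloway and Vega \cite{GV}. A version of Galloway's null maximum principle \cite{GalNull} then treats timelike and null limits at once. On a Cauchy surface the relevant equation is Jang's equation, whose solutions blow up at marginally outer trapped surfaces \cite{SY}. The blow-up at strictly stable surfaces is described in \cite{Metzger,Yu}. We must also handle degenerate ones, which we do by a center manifold reduction. The outcome is that the spacetime splits or contains a region foliated by totally geodesic null hypersurfaces, the structure which also appears in \cite{GL25,GLO}. In the second case we use Kundt coordinates, as is done in \cite{GLO}, to show that a complete light ray can remain in this region only if it generates a leaf.

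Section \ref{sec:prelim} collects background material, Section \ref{sec:hawking} proves the first ingredient, and Section \ref{sec:main} deduces the main result. The second ingredient occupies Section \ref{sec:rigid}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $(M,g)$ is a smooth, connected, globally hyperbolic spacetime of dimension $n+1\ge3$ and signature $(-+\cdots+)$, with Lorentzian distance $d$. We fix a Cauchy temporal function $\tau$ \cite{BS}, call its level sets \emph{slices}, and put $\Sigma=\{\tau=0\}$. The future unit normal of a slice is $e_0$ and its second fundamental form is $K$. For causality theory we refer to \cite{BEE,HE}. Positive constants $c,C$ may change from line to line.

\subsection{Light rays}

Inextendible unparametrized null geodesics form a manifold of dimension $2n-1$, identified with the unit tangent bundle of $\Sigma$. ``Almost every'' refers to its Lebesgue measure class, which does not depend on $\Sigma$. Future-directed affinely parametrized null geodesics, up to translation of the parameter, form the symplectic manifold $T^*\Sigma\setminus0$, with Liouville measure $\mu$. We use two standard facts.

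\begin{itemize}
\item[(L1)] Let $S$ be a Borel subset of an acausal spacelike hypersurface with future unit normal $N$. The null geodesics $\eta$ crossing $S$ with energy $-g(\eta',N)<\e$ have measure $c_n\e^n|S|$, where $c_n$ is the volume of the unit $n$-ball. This holds because the geodesic flow is symplectic.
\item[(L2)] If $Z\subset M$ has measure zero, then for almost every $\eta$ the set $\{s:\eta(s)\in Z\}$ has measure zero. This is Fubini's theorem for the submersion $(\eta,s)\mapsto\eta(s)$.
\end{itemize}

The future timelike cut locus of a point has measure zero. The pairs $x\ll y$ with $y$ outside the cut locus of $x$ form an open set, on which $d$ is smooth \cite{BEE,McCann,TG}.

\begin{Definition}
A null geodesic $\eta$ is \emph{future long} if $d(x,\eta(s))\to\infty$ towards its future end for every $x\in I^-(\eta)$. \emph{Past long} is defined dually.
\end{Definition}

\subsection{Marginally outer trapped surfaces}

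A hypersurface $S$ of a slice, with unit normal $\nu$, has null second fundamental form $\chi=(K+\nabla\nu)|_{TS}$ and null expansion $\theta=\operatorname{tr}\chi$. It is a \emph{marginally outer trapped surface} (MOTS) if $\theta=0$. Let $S$ be a compact connected MOTS without boundary. The linearization of $\theta$ under normal variations is an operator $L=-\Delta+\text{lower order terms}$. It has a real, algebraically simple principal eigenvalue $\lambda$, and all other eigenvalues have larger real part. The corresponding eigenfunctions $\varphi$ of $L$ and $\varphi^*$ of its adjoint are positive (see \cite{AMS}), and we normalize $\int\varphi\varphi^*=1$. With $m=\varphi\varphi^*$ there is a vector field $X$ on $S$ such that
\begin{equation}\label{eq:ground}
\varphi^*L(\varphi\psi)=-\dv(m\nabla\psi)+mX\cdot\nabla\psi+\lambda m\psi,\qquad \dv(mX)=0 .
\end{equation}
The second identity follows by integrating the first.

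\subsection{Center manifolds}

\begin{Theorem}[Mielke \cite{Mielke}; see {\cite[Ch.~2]{HI}}]\label{thm:cm}
Let $\mathcal Z\subset\mathcal X$ be Hilbert spaces, continuously and densely embedded. Let $\mathcal A:\mathcal Z\to\mathcal X$ be bounded and linear, and let $\mathcal R:\mathcal Z\to\mathcal X$ be smooth near $0$ with $\mathcal R(0)=0$, $D\mathcal R(0)=0$. Suppose that the spectrum of $\mathcal A$ in some strip $|\operatorname{Re}\zeta|<\delta$ is $\{0\}$, with finite-dimensional spectral subspace $\mathcal E$, and that $\|(i\omega-\mathcal A)^{-1}\|_{\mathcal X\to\mathcal X}=O(1/|\omega|)$ for real $\omega\to\pm\infty$. Then for every $r$ there is a $C^r$ graph in $\mathcal Z$ over a neighborhood of $0$ in $\mathcal E$, tangent to $\mathcal E$ at $0$, with the following property. Small solutions of the ordinary differential equation obtained by restricting $\xi'=\mathcal A\xi+\mathcal R(\xi)$ to the graph and projecting spectrally to $\mathcal E$ lift to solutions of the full equation. If the equation is reversible under an isometric involution, the graph can be chosen invariant under it.
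\end{Theorem}

\section{A Hawking-type theorem for light rays}\label{sec:hawking}

In this section the Cauchy surfaces need not be compact.

\begin{Theorem}\label{thm:long}
Suppose that $\Ric(X,X)\ge-\kappa$ for some $\kappa\ge0$ and all unit timelike $X$. Then almost every null geodesic is future incomplete or future long.
\end{Theorem}

\begin{proof}
Fix $x_0\ll x_1$, a number $\Lambda$, and a compact subset of $T^*\Sigma\setminus0$. Let $\mathcal G$ consist of those $\eta$ in this set for which $d(x_0,\eta(s))\le\Lambda$ for all $s$. Let $\ell(\eta)$ be the affine length of the part of $\eta$ in $I^+(x_1)$. We claim that
\begin{equation}\label{eq:finite}
\int_{\mathcal G}\ell\,d\mu<\infty .
\end{equation}
This proves the theorem. Indeed, $d(x,\eta(s))$ is nondecreasing in $s$. If it is bounded for some $x\in I^-(\eta)$, we can choose $x\ll x_0\ll x_1\in I^-(\eta)$ with $x_0,x_1$ in a fixed countable dense set. So countably many sets $\mathcal G$ suffice, and $\ell(\eta)<\infty$ means that $\eta$ is future incomplete.

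Let $x_r$, $r\in[0,1]$, be a smooth timelike curve from $x_0$ to $x_1$. For $y\in I^+(x_1)$ outside the cut locus of $x_r$, let $\xi_r(y)$ be the unit initial velocity of the maximizing geodesic from $x_r$ to $y$. Let $E_r$ be the set of such $y$ with
\[
d(x_r,y)\le\Lambda,\qquad -g(\dot x_r,\xi_r(y))\le2\Lambda .
\]
Almost every $y\in I^+(x_1)$ lies outside the cut locus of $x_r$ for almost every $r$. For such $y$, the nonnegative nonincreasing function $r\mapsto d(x_r,y)$ has derivative $g(\dot x_r,\xi_r(y))$ almost everywhere. If $d(x_0,y)\le\Lambda$, it follows that $y\in E_r$ for a set of $r$ of measure at least $1/2$. By (L2), for almost every $\eta\in\mathcal G$,
\begin{equation}\label{eq:average}
\ell(\eta)\le2\int_0^1\big|\{s:\eta(s)\in E_r\}\big|\,dr .
\end{equation}

Fix $r$ and put $S_t=E_r\cap\{d(x_r,\cdot)=t\}$. This lies in an acausal spacelike hypersurface. The directions $\xi_r$ which occur range over a compact set, uniformly in $r$. Raychaudhuri's equation bounds the Jacobian of the exponential map before the cut locus, so $|S_t|\le C$ for all $r$ and all $t\le\Lambda$. Let $e_t(\eta)$ be the energy with which $\eta$ crosses $S_t$, with $e_t(\eta)=\infty$ if it does not. The energy is the derivative of $d(x_r,\eta(s))$, so
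\[
\big|\{s:\eta(s)\in E_r\}\big|=\int_0^\Lambda\frac{dt}{e_t(\eta)} .
\]
By (L1), and because $n\ge2$,
\[
\int_{\mathcal G}\frac{d\mu}{e_t}=\int_0^\infty\mu\big(\mathcal G\cap\{e_t<\e\}\big)\frac{d\e}{\e^2}\le\mu(\mathcal G)+C\int_0^1\e^{n-2}d\e\le C .
\]
Together with \eqref{eq:average} this gives \eqref{eq:finite}.
\end{proof}

\begin{Corollary}[Hawking's theorem for light rays]
Suppose that $(M,g)$ obeys the SEC and has a smooth spacelike Cauchy surface with mean curvature at most $-c<0$. Then almost every null geodesic is future incomplete. The same holds if $\Ric\ge-\kappa$ on unit timelike vectors and $c>\sqrt{n\kappa}$.
\end{Corollary}

\begin{proof}
By the usual focusing argument \cite{HE,AG}, the timelike curves to the future of this surface have uniformly bounded length. So no null geodesic is future long.
\end{proof}

\section{A null Bartnik-type splitting}\label{sec:main}

\begin{Theorem}\label{thm:main}
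Let $(M,g)$ be a cosmological spacetime of dimension at least $3$. Then either $(M,g)$ splits, or almost every null geodesic of $(M,g)$ is incomplete.
\end{Theorem}

\noindent\emph{Remark.} De Sitter spacetime shows that the SEC cannot be replaced by the DEC, and Schwarzschild spacetime shows that spatial compactness is needed. Expanding flat dust models on a torus are future complete, so the time direction cannot be prescribed. Finally, the exceptional set can be nonempty. Bartnik's example \cite[Ex.~1]{Bartnik} (see also \cite{LO}) joins an expanding dust universe to its time reverse along a full Schwarzschild horizon, whose generators are complete.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $(M,g)$ does not split. Let $\mathcal G$ be the set of complete null geodesics which are both future long and past long. By Theorem \ref{thm:long} and its time dual, it suffices to show that $\mathcal G$ has measure zero.

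Let $F$ be the union of the sets $I^+(\eta)$, $\eta\in\mathcal G$. Every $\eta\in\mathcal G$ lies in $\overline F$. The achronal boundary $\p F$ has measure zero, so by (L2) the geodesics contained in it are negligible. Any other $\eta\in\mathcal G$ meets $F$, so $I^-(\eta)\cap I^+(\bar\eta)\ne\emptyset$ for some $\bar\eta\in\mathcal G$. By Theorem \ref{thm:exceptional} below, $\eta$ crosses $\Sigma$ in the direction $e_0+\nu$ normal to a compact connected MOTS with $\lambda=0$.

Let $S$ be such a MOTS. For normal graphs $w$ over $S$ and constants $a$, the map
\[
(w,a)\mapsto\Big(\theta(w)-a\varphi,\ \int w\varphi^*\Big)
\]
from $C^{2,\alpha}\times\R$ to $C^{\alpha}\times\R$ has invertible derivative at $0$. Hence all MOTS sufficiently close to $S$ belong to one smooth one-parameter family of hypersurfaces. The space of compact co-oriented hypersurfaces is second countable, so countably many such families contain every MOTS with $\lambda=0$. The unit normals of one family form the $C^1$ image of an $n$-manifold in the unit tangent bundle of $\Sigma$. Since $n<2n-1$, this image has measure zero.
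\end{proof}

\begin{Corollary}\label{cor:null}
A null geodesically complete cosmological spacetime of dimension at least $3$ splits.
\end{Corollary}

This contains the splitting statement of \cite[Thm.~3.1]{GLO}. It also answers the question, raised after \cite[Thm.~4.1]{GLO}, whether the splitting theorem for null foliated spacetimes proved there holds in higher dimensions under the SEC. Since Ricci flat $3$-manifolds are flat, we further obtain:

\begin{Corollary}
In a non-flat, globally hyperbolic, $4$-dimensional vacuum spacetime with compact Cauchy surfaces, almost every null geodesic is incomplete.
\end{Corollary}

\section{Long light rays in cosmological spacetimes}\label{sec:rigid}

\subsection{The main result}

From now on $(M,g)$ is cosmological.

\begin{Theorem}\label{thm:exceptional}
Let $\eta$ be a future complete, future long null geodesic, and let $\bar\eta$ be a past long null geodesic with $I^-(\eta)\cap I^+(\bar\eta)\neq\emptyset$. Then either $(M,g)$ splits, or $\eta$ crosses $\Sigma$ in the direction $e_0+\nu$ normal to a compact connected MOTS with $\lambda=0$.
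\end{Theorem}

Subsections \ref{sub:horo} and \ref{sub:barriers} develop the tools. In Subsection \ref{sub:global} we show that, unless $(M,g)$ splits, part of $\p I^-(\eta)$ is a leaf of a totally geodesic null foliation. Subsection \ref{sub:kundt} shows that $\eta$ generates a leaf.

\subsection{Limits of light cones in one higher dimension}\label{sub:horo}

Let $\hM=M\times\R$ with metric $g+dz^2$. It is globally hyperbolic with slices $\{\tau=\mathrm{const}\}\times\R$, and it obeys the null energy condition because $M$ obeys the SEC. We put $\hS=\Sigma\times\R$ and $A_\Sigma=A\cap\hS$, and write $A+c$ for the translate of $A$ by $c$ in the $z$-direction. Limits of closed sets are Kuratowski limits. Recall that, with the empty set included, this convergence is that of a compact metrizable space. For $p,q\in M$ let
\[
A(q,a)=\{(x,z):x\in J^+(q),\ z\le d(q,x)-a\},\quad
B(p,a)=\{(x,z):x\in J^-(p),\ z\ge a-d(x,p)\}.
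\]
In the region $z>-a$, the set $A(q,a)$ agrees with the causal future of $(q,-a)$.

\begin{Definition}
A \emph{future horoset} is a nonempty limit of sets $A(q_k,a_k)$ with $a_k\to\infty$. A \emph{past horoset} is a nonempty limit of sets $B(p_k,a_k)$ with $a_k\to\infty$.
\end{Definition}

\begin{Definition}
Let $D$ be a relatively closed subset of an open subset of a slice of $\hM$. Suppose that, locally for some $r>0$, every boundary point of $D$ lies on the boundary of a closed $r$-ball contained in $D$. We call $D$ a \emph{subsolution} if, whenever a smooth function $\zeta$ with $\nabla\zeta\ne0$ has a local maximum on $D$, its level set has $\theta\le0$ at that point for the normal $\nabla\zeta/|\nabla\zeta|$. We call $D$ a \emph{supersolution} if $\theta\ge0$ at local minima.
\end{Definition}

Reversing the time orientation, the sign of $z$ and all normals $\nu$ interchanges future and past horosets, as well as subsolutions and supersolutions. Every statement below thus has a \emph{dual}.

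\begin{Lemma}[Basic properties]\label{lem:basic}
Let $A$ be a future horoset.
\begin{enumerate}
\item[(i)] $J^+(A)=A$, and $A-c\subset A$ for $c\ge0$. Translates and nonempty limits of future horosets are future horosets.
\item[(ii)] Each point of $A$ is the future endpoint of a past inextendible causal curve in $A$. For points of $\p A$ this curve is a null geodesic in $\p A$.
\item[(iii)] If $A_k\to A$, where the $A_k$ are future horosets or sets $A(q_k,a_k)$, then $(A_k)_\Sigma\to A_\Sigma$.
\item[(iv)] The intersection of $A$ with each slice is a subsolution, with $r$ depending only on the slice.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (i) follows from the openness of $\ll$ and a diagonal argument. Part (ii) is the limit curve theorem, since the vertices $(q_k,-a_k)$ leave every compact set. For (iii), let $x\in A_\Sigma$. By (ii) there are points of $A$ near $x$ with $\tau<0$. Approximate them by points of $A_k$ and move these to $\hS$ along a timelike vector field.

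For (iv), follow the null geodesic of (ii) back from a boundary point $x$ of $A_\Sigma$ by a small fixed amount of $\tau$. The causal future of the point reached cuts out of $\hS$ a smooth domain in $A_\Sigma$ with $x$ on its boundary. Its geometry is uniformly bounded, as $\Sigma$ is compact. This gives the balls.

Now let $\zeta$ have a local maximum on $A_\Sigma$ at $x$, which we may assume strict. By (iii), $\zeta$ has local maxima on $A(q_k,a_k)_\Sigma$ at points $x_k\to x$. Each $x_k$ is the endpoint of an achronal null geodesic from $(q_k,-a_k)$. Normalize its final velocity to be $e_0+\nu$. Then $|\dot z|\le1$, so its affine length $\ell_k$ is at least $z(x_k)+a_k\to\infty$. The light cone of its midpoint is smooth near $x_k$ and has $\theta\le2n/\ell_k$ there, by Raychaudhuri's equation. Its section touches the level set of $\zeta$ from the inside. So that level set has $\theta\le2n/\ell_k$ at $x_k$, and we let $k\to\infty$.
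\end{proof}

We write $A_\Sigma=\{z\le u\}$ for a future horoset and $B_\Sigma=\{z\ge-v\}$ for a past horoset. The \emph{heights} $u,v:\Sigma\to[-\infty,\infty]$ are upper semicontinuous. Let $A^\sharp$ and $A^\flat$ be the limits of $A+c$ as $c\to-\infty$ and $c\to+\infty$. They are $z$-invariant future horosets, unless empty, and
\[
A^\sharp_\Sigma=\{u=\infty\}\times\R,\qquad A^\flat_\Sigma=\overline{\{u>-\infty\}}\times\R .
\]
The sets $B^\sharp,B^\flat$ are defined dually. By the ball property, $u$ is locally bounded below on a dense open subset of $\overline{\{u>-\infty\}}$.

Take Gaussian coordinates about a smooth hypersurface $\{t=0\}$ in $\hS$. Up to a positive factor, equal to $1$ for $w=0$, the null expansion of a graph $t=w$ with normal towards increasing $t$ is an elliptic operator
\[
Q[w]=-\dv a(\cdot,w,Dw)+b(\cdot,w,Dw)
\]
with $a,b$ smooth.

\begin{Lemma}[Graphs]\label{lem:graph}
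If a subsolution lies in $\{t\le0\}$ and contains a point of $\{t=0\}$, then near that point it has the form $\{t\le w\}$, with $w$ semiconvex and $Q[w]\le0$ weakly. If subsolutions with a common radius $r$ converge to $\{t\le0\}$, then they eventually have this form in a fixed strip over any compact part of $\{t=0\}$, and $w\to0$ in the Lipschitz norm.
\end{Lemma}

\begin{proof}
An interior $r$-ball which comes close to $\{t=0\}$ but stays below $\{t=\e\}$, with $\e$ small, has normal close to $\p_t$ there. So the set is the region below the supremum $w$ of the graphs of such balls, and $w$ is semiconvex with small gradient. Where $w$ is twice differentiable, $Q[w]\le0$. For mollifications $w_j$, the functions $Q[w_j]$ are bounded above and converge to $Q[w]$ almost everywhere. Fatou's lemma gives the weak inequality.
\end{proof}

If $Q[w_1]\le0\le Q[w_2]$ weakly and both functions are Lipschitz, then $\omega=w_2-w_1$ is a weak supersolution of a linear, uniformly elliptic equation in divergence form with bounded coefficients. Where $\omega\ge0$, the \emph{weak Harnack inequality} \cite[Thm.~8.18]{GT} bounds the integral of $\omega$ over a compact connected interior set by a constant times its infimum there.

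\begin{Lemma}[Touching]\label{lem:touch}
Let a subsolution and a supersolution have disjoint interiors. Then their intersection is a smooth MOTS, and near each of its points the two sets are its two closed sides, with $\nu$ pointing into the supersolution. In particular, the intersection is open and closed in each of the two boundaries.
\end{Lemma}

\begin{proof}
At a common point, each set lies outside an interior ball of the other. By Lemma \ref{lem:graph} the sets are locally $\{t\le w_1\}$ and $\{t\ge w_2\}$, where $w_1\le w_2$ with equality at the point. The weak Harnack inequality gives $w_1=w_2$. This function is semiconvex and semiconcave, so it is a $C^{1,1}$ solution of $Q=0$, and hence smooth.
\end{proof}

\begin{Lemma}[Smooth boundaries are totally geodesic]\label{lem:rigid}
Let $B$ be a past horoset and $\Gamma\subset\hS$ a connected MOTS near each point of which $B_\Sigma$ is the closed side into which $\nu$ points. Then the future inextendible null geodesics leaving $\Gamma$ in the direction $e_0+\nu$ lie in $\p B$ and form an immersed totally geodesic null hypersurface. If $\Gamma$ is a closed subset of $\hS$, then it is either a cylinder $S\times\R$ or the graph of a smooth function on all of $\Sigma$, transverse to $\p_z$.
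\end{Lemma}

\begin{proof}
By the dual of Lemma \ref{lem:basic}(ii), a future inextendible null geodesic in $\p B$ starts at each point of $\Gamma$. The pasts of its points lie in $B$, so its direction is $e_0+\nu$. Since $\p B$ is achronal, it has no focal point. These geodesics therefore form an immersed null hypersurface, and by invariance of domain each small sheet is open in $\p B$. The dual of Lemma \ref{lem:basic}(iv) gives $\theta\ge0$ on every later slice. As $\theta=0$ initially, Raychaudhuri's equation forces $\chi\equiv0$.

Put $\sigma=\langle\nu,\p_z\rangle\ge0$. From $\chi=0$ and $K(\p_z,\cdot)=0$ we get
\[
X(\sigma)=-K(X,\p_z-\sigma\nu)=\sigma K(X,\nu),\qquad X\in T\Gamma .
\]
So $|X(\sigma)|\le C\sigma|X_\Sigma|$, where $X_\Sigma$ is the projection of $X$ to $\Sigma$. Either $\sigma\equiv0$ and $\Gamma$ is a cylinder, or $\sigma>0$. In the second case $\sigma$ stays bounded below along lifts of paths of finite length in $\Sigma$. Since $\Gamma$ is closed, such paths lift entirely, and $\Gamma\to\Sigma$ is a covering. It is injective because $B_\Sigma$ is closed upwards.
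\end{proof}

\begin{Lemma}[Splitting]\label{lem:split}
Let $A$ be a future and $B$ a past horoset such that $A_\Sigma$ and $B_\Sigma$ have disjoint interiors. If some component of $A_\Sigma\cap B_\Sigma$ is not a cylinder, then $(M,g)$ splits.
\end{Lemma}

\begin{proof}
By Lemmas \ref{lem:touch} and \ref{lem:rigid}, that component is a graph $\Gamma=\{z=f\}$ over $\Sigma$. By Lemma \ref{lem:rigid} and its dual, its inextendible normal null geodesics form an immersed totally geodesic null hypersurface. Along each of them $\dot z$ is a positive constant, so this hypersurface is transverse to $\p_z$. Following the geodesics to a slice and projecting gives a local diffeomorphism from $\Gamma$ to that slice of $M$. It depends continuously on $\tau$ and is a diffeomorphism for $\tau=0$, hence for all $\tau$. So the hypersurface is the graph of a smooth function $b$ on $M$, increasing to the future, with $g(\nabla b,\nabla b)=-1$ and $\Hess b=0$.

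Using $b$ and the projection to $\Sigma$ along $\nabla b$, we embed $M$ isometrically as an open subset of $(\R\times\Sigma,-dt^2+h)$, where $h=g|_\Sigma+df^2$. Since $B$ is nonempty, $d(x,p_k)\to\infty$ for some $x$, so $b$ is unbounded above. Suppose that a point $(\beta,y)$ with $\beta>f(y)$ is missing from the image. Then so are all points above it. Choose $x\in M$ with $b(x)>\max(\beta,\max f)+\operatorname{diam}h$. In the product there is a past directed causal curve from $x$ to a missing point which stays above $\max f$. Its initial part is past inextendible in $M$, starts in $I^+(\Sigma)$ and misses $\Sigma$, which is impossible. The dual argument applies below $\Sigma$. So $M$ is the whole product, and the SEC gives $\Ric_h\ge0$.
\end{proof}

\subsection{Barriers near a marginally outer trapped surface}\label{sub:barriers}

Let $S\subset\Sigma$ be a compact connected MOTS and $t$ the signed distance to $S$, increasing along $\nu$. Conditions such as $t>0$ always refer to a small neighborhood of $S$. We use graphs $t=w(y,z)$ over the cylinder $S\times\R$. The operator $Q$ is invariant under translations and reflections in $z$, and its linearization at $0$ is $-\p_z^2+L$.

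\begin{Definition}
Upper semicontinuous functions $v_k:O\to[-\infty,\infty)$ on an open set $O\subset\Sigma$ form a \emph{past sequence} if, whenever $a_k\to\infty$, every nonempty subsequential limit of $\{z\ge a_k-v_k\}$ is the trace on $O\times\R$ of a past horoset. \emph{Future sequences} are defined dually. A past sequence defined near $S$ \emph{exposes} $S$ if $v_k=-\infty$ on $\{t<0\}$ and $\sup_{O'}v_k\to\infty$ for every nonempty open $O'\subset\{t>0\}$.
\end{Definition}

Lemma \ref{lem:basic} gives two kinds of past sequences. One is $v_k=d(\cdot,p_k)$, extended by $-\infty$ outside $J^-(p_k)$. The other is $v_k=v+k$ on $\{v<\infty\}$, where $v$ is the height of a past horoset.

A \emph{barrier} is a small smooth function $w$ on $S\times[z_1,z_2]$ with $w_z<0$ for $z_1<z<z_2$. Its graph can be written as $\{z=f\}$, with $f$ continuous on the compact \emph{ring} $R=\{w(\cdot,z_2)\le t\le w(\cdot,z_1)\}\subset\Sigma$. The \emph{inner edge} of $R$ is $t=w(\cdot,z_1)$ and the \emph{outer edge} is $t=w(\cdot,z_2)$. An edge is \emph{turning} if the even reflection of $w$ across it is smooth.

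\begin{Lemma}[Sliding]\label{lem:slide}
Let $w$ be a barrier with $Q[w]\le0$, and let $v_k$ be a past sequence near $R$ with $\max_Rv_k\to\infty$. Call the inner edge blocked if it is turning, and the outer edge blocked if all $v_k$ equal $-\infty$ on a fixed neighborhood of it. Then some edge is not blocked, and for every neighborhood $O$ of the unblocked edges
\[
\max_R(v_k+f)-\sup_{O\cap R}(v_k+f)\to0 .
\]
Dually, if $Q[w]\ge0$, the outer edge is turning, and $u_k$ is a future sequence with $\max_Ru_k\to\infty$, the same holds for $u_k-f$ and neighborhoods of the inner edge.
\end{Lemma}

\begin{proof}
Let $a_k=\max_R(v_k+f)$ and let $O$ be open, and empty if both edges are blocked. Suppose that along a subsequence $v_k+f\le a_k-\delta$ on $O\cap R$, with $\delta>0$. Let $B$ be a limit of $\{z\ge a_k-v_k\}$. Near the graph $\Gamma$ of $w$, away from its edges, $B$ lies in $\{t\ge w\}$. This is also true near a turning edge, for the reflected extension of $w$. A limit of maximum points gives a point of $B\cap\Gamma$ which lies neither over $O$ nor over a blocked outer edge. By Lemma \ref{lem:touch}, $B$ contains $\Gamma$. But near the outer edge $B$ is either empty or contained in $\{z\ge f+\delta\}$, a contradiction.
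\end{proof}

\paragraph{Exact barriers when $\lambda=0$.}
Solve $Q[w]=0$ for $w_{zz}$, and regard it as an evolution equation in $z$ for $(w,w_z)$. Take $\mathcal X=H^{s+1}(S)\times H^s(S)$ and $\mathcal Z=H^{s+2}(S)\times H^{s+1}(S)$ with $s$ large. The linear part is $\mathcal A(w,\pi)=(\pi,Lw)$. Its eigenvalues are the square roots of those of $L$. Hence its only spectrum in a strip about the imaginary axis is $0$, with spectral subspace spanned by $(\varphi,0)$ and $(0,\varphi)$. The resolvent bound holds for $1-\Delta$ in place of $L$ by the spectral theorem, and $\mathcal A$ differs from that operator by a bounded operator on $\mathcal X$. The equation is reversible under $(w,\pi)\mapsto(w,-\pi)$.

We apply Theorem \ref{thm:cm} with $r$ large, using the coordinates $\rho=\int w\varphi^*$ and $p=\int w_z\varphi^*$. We obtain
\[
\Phi(\rho,p)=\rho\varphi+O(\rho^2+p^2),\qquad G(\rho,p)=O(\rho^2+p^2),
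\]
both even in $p$, such that $w=\Phi(\rho,\rho')$ solves $Q[w]=0$ whenever $\rho(z)$ is a small solution of $\rho''=G(\rho,\rho')$. By evenness, $w_z=\rho'(\varphi+o(1))$. The \emph{leaves} $S_\rho=\{t=\Phi(\rho,0)\}$ foliate a neighborhood of $S=S_0$.

Write $G(\rho,p)=\widetilde G(\rho,p^2)$, with $\widetilde G$ of class $C^1$ and extended to negative second argument. Then $Y=\rho'^2$ satisfies
\[
\frac{dY}{d\rho}=2\widetilde G(\rho,Y).
\]
Let $Y_\e$ be the solution with $Y_\e(0)=\e$. It is strictly increasing in $\e$. Suppose that $Y_\e>0$ on a compact interval, except possibly for simple zeros at the ends. Solving $\rho'=-\sqrt{Y_\e(\rho)}$ then gives a barrier with $Q[w]=0$, and simple zeros give turning edges. Multiple zeros are equilibria of the equation for $\rho$.

All zeros of $Y_\e$ are simple for almost every $\e$, by Sard's theorem applied to the map which sends $\rho$ to the value at $0$ of the solution through $(\rho,0)$. We only use such $\e\neq0$. For small $\e>0$ we have $Y_\e=\e(1+o(1))$ on $[-\e^{2/3},0]$, and the edge belonging to $\rho=-\e^{2/3}$ lies in $\{t<0\}$.

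\begin{Definition}
$S$ is \emph{confining} if $\lambda>0$, or if $\lambda=0$ and $Y_0>0$ on some interval $(0,\rho_0]$. It is \emph{neutral} if $\lambda=0$ and $Y_0=0$ on some interval $[0,\rho_0]$, $\rho_0>0$.
\end{Definition}

In the neutral case the leaves $S_\rho$, $0\le\rho\le\rho_0$, are MOTS. The normal speed of this foliation is a positive function in the kernel of their stability operators, so they all have $\lambda=0$.

\begin{Lemma}[Dichotomy]\label{lem:dichotomy}
If a past sequence exposes $S$, then $S$ is confining or neutral.
\end{Lemma}

\begin{proof}
Suppose that $\lambda<0$. Let $j(z)=e^{-\beta^2z^2}-\frac12$ with $20\beta^2<|\lambda|$. Then $-j''+\lambda j<0$ on an interval $[0,z_2]$ with $j(z_2)<0$. For small $\e>0$, $w=\e j\varphi$ is a barrier with $Q[w]<0$ and both edges blocked, contrary to Lemma \ref{lem:slide}. So we may assume $\lambda=0$. If $Y_0$ were negative at some small $\rho>0$, then $Y_\e$, taken from $-\e^{2/3}$ to its first positive zero, would give the same contradiction. Hence $Y_0\ge0$ for small $\rho\geq0$.

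It remains to exclude that $Y_0>0$ on an interval $(\rho_-,\rho_+)$ and vanishes at both ends, where $0\le\rho_-<\rho_+$ are small. Both zeros would be multiple. The corresponding solution $w$ is then defined for all $z$. Its graph $\Gamma=\{z=f\}$ is a closed subset of $\hS$ which lies over the open region between $S_{\rho_-}$ and $S_{\rho_+}$. Fix $\rho_1\in(\rho_-,\rho_+)$, and normalize $f=0$ on the cross-section $E$ belonging to $\rho_1$.

Consider the barrier given by $Y_\e$ on $[-\e^{2/3},\rho_1]$, and the barrier given by $Y_{-\e}$ from $\rho_1$ to its next zero. The only unblocked edge of each is the one at $\rho_1$, and we normalize their functions $f^\pm_\e$ to vanish there. As $\e\to0$ these edges converge to $E$, and $f_\e^\pm\to f$ locally uniformly on the respective sides of $E$. Choose compact neighborhoods $O_i$ shrinking to $E$, then $\e_i\to0$, and then $k_i$ large. By Lemma \ref{lem:slide} we can arrange that
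\[
a_i:=\max_{O_i}v_{k_i}\to\infty,\qquad v_{k_i}+f^\pm_{\e_i}\le a_i+o(1)\ \text{ on the two rings.}
\]
A limit of the sets $\{z\ge a_i-v_{k_i}\}$ is the trace of a past horoset which lies above $\Gamma$ and contains a point of $E\times\{0\}\subset\Gamma$. By Lemmas \ref{lem:touch} and \ref{lem:rigid}, $\Gamma$ is a cylinder or a graph over all of $\Sigma$. It is neither.
\end{proof}

\begin{Lemma}[Neutral surfaces]\label{lem:neutral}
Let $S$ be neutral and exposed by $v_k$. For each small $\rho_1>0$ there is a past horoset $B$ such that $B_\Sigma=\{\rho\ge\rho_1\}\times\R$ near each point of $S_{\rho_1}\times\R$. Moreover, $v_k$ is not of the form $v+k$ with $v$ finite on $\{t>0\}$.
\end{Lemma}

\begin{proof}
Here $\rho$ denotes the leaf parameter. Use the barriers given by $Y_\e$ on $[-\e^{2/3},\rho_1]$, with $f_\e=0$ on the inner edge. As $\e\to0$ we have $Y_\e\to0$. So the inner edge converges to $S_{\rho_1}$, and $f_\e\to\infty$ locally uniformly on $\{0\le\rho<\rho_1\}$. Lemma \ref{lem:slide} and a diagonal argument as in the last proof give a past horoset which contains a point over $S_{\rho_1}$ and no point over $\{\rho<\rho_1\}$. Now apply Lemma \ref{lem:touch}. If $v_k=v+k$, Lemma \ref{lem:slide} bounds $v+f_\e$ above, uniformly in $\e$. This forces $v=-\infty$ on $\{0<\rho<\rho_1\}$.
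\end{proof}

\begin{Lemma}[Confining surfaces]\label{lem:confining}
Let $S$ be confining. There is a compact set $E\subset\{t>0\}$ with the following property. For every $x\in\{t>0\}$ close enough to $S$ and every future sequence $u_k$ on $\Sigma$, there are a neighborhood $R$ of $x$ and a constant $C$ such that, if $\max_Ru_k\to\infty$, then $\max_Ru_k\le\max_Eu_k+C$ for large $k$.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:slide}, it suffices to find barriers with $Q[w]\ge0$ whose inner edges lie in the interior of a fixed $E$, and whose outer edges are turning and converge to $S$ from $\{t>0\}$. If $\lambda>0$, take $w=\e\varphi\cosh\beta z$ on $[z_1,0]$, where $0<\beta^2<\lambda$ and $\e\cosh\beta z_1$ is a small fixed number. If $\lambda=0$, fix a small $\rho_1>0$ and use $Y_{-\e}$ between its last zero below $\rho_1$ and $\rho_1$.
\end{proof}

\begin{Lemma}[Blow-up]\label{lem:blowup}
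Let $B$ be a past horoset with height $v$. Suppose that near $S$ we have $v<\infty$ and $\overline{\{v>-\infty\}}=\{t\ge0\}$. Then $S$ is confining and $v\to-\infty$ at $S$. For large $z$, the set $B_\Sigma$ is given in a fixed strip by $\{t\ge w_B\}$, where $w_B>0$, $Q[w_B]\ge0$ weakly, and $w_B,Dw_B\to0$ uniformly as $z\to\infty$.
\end{Lemma}

\begin{proof}
If $B$ met $S\times\R$, it would contain this cylinder by Lemma \ref{lem:touch}, contrary to $v<\infty$. So $v\to-\infty$ at $S$. The translates $B_\Sigma-c$ converge to $\{t\ge0\}$ as $c\to\infty$, and the dual of Lemma \ref{lem:graph} gives $w_B$. In particular $v$ is finite on $\{t>0\}$ near $S$, so $v+k$ exposes $S$. Lemmas \ref{lem:dichotomy} and \ref{lem:neutral} show that $S$ is confining.
\end{proof}

The next result is a maximum principle at the infinite end of the cylinder.

\begin{Proposition}[No supremum at the wall]\label{prop:wall}
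In the setting of Lemma \ref{lem:blowup}, let $A$ be a future horoset whose height $u$ satisfies $u<\infty$ on $\{t>0\}$. If $u+v<c_*\le\infty$ on $\{t>0\}$, then $\limsup_{t\downarrow0}(u+v)<c_*$.
\end{Proposition}

\begin{proof}
Near $S$, the union $A_\Sigma\cup\{t\le0\}$ is a subsolution whose downward translates converge to $\{t\le0\}$. By Lemma \ref{lem:graph}, for large $z$ it is given by $\{t\le w_A\}$, where $w_A\ge0$, $Q[w_A]\le0$ weakly, and $w_A,Dw_A\to0$. If $c_*<\infty$, we translate $A$ so that $c_*=0$, and then $w_A<w_B$.

For $c\ge-1$ write $w_B(y,z)-w_A(y,z+c)=\varphi\psi$. This function is a supersolution of a linear equation whose coefficients converge uniformly to those of $-\p_z^2+L$ as $z\to\infty$. By \eqref{eq:ground}, for compactly supported Lipschitz $\xi\ge0$,
\begin{equation}\label{eq:weak}
\int m\,\big(D\psi\cdot D\xi+\xi X\cdot\nabla\psi+\lambda\psi\xi\big)\ge-\int\delta(z)\,(|\psi|+|D\psi|)(\xi+|D\xi|),
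\end{equation}
where $\delta(z)\to0$ independently of $c$. Here $D$ is the gradient on $S\times\R$ and $\nabla$ is the gradient on $S$.

\emph{The case $\lambda>0$.} Fix $z_0$ large and suppose that $\psi>0$ at $z=z_0$. Test \eqref{eq:weak} on $z\ge z_0$ with $\xi=\psi_-e^{-\beta z}$, where $\psi_-=\max(-\psi,0)$ and $\beta>0$ is small. This is allowed by a cutoff, as $\psi$ and $D\psi$ are bounded. The $X$-term integrates to zero, and we get
\[
\int e^{-\beta z}\big(|D\psi_-|^2+\psi_-^2\big)\le C\Big(\beta+\sup_{z\ge z_0}\delta\Big)\int e^{-\beta z}\big(|D\psi_-|^2+\psi_-^2\big).
\]
So $\psi\ge0$ for $z\ge z_0$, and $\psi>0$ by the weak Harnack inequality. This says that $u+v<c$ near $S$. The condition at $z_0$ holds for large $c$. If $c_*=0$, it also holds for some $c<0$. This proves the claim.

\emph{The case $\lambda=0$.} Let $w_*$ be the solution given by $Y_0$. It is defined for all large $z$ and decreases to $0$. Write its graph as $\{z=f\}$, so that $f\to\infty$ at $S$. For large $s$ put
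\[
\alpha(s)=\max_{\{f=s\}}(u-f),\qquad\beta(s)=\max_{\{f=s\}}(v+f).
\]
Apply Lemma \ref{lem:slide} to $u+k$ with the barriers from $Y_{-\e}$ used in Lemma \ref{lem:confining}, and to $v+k$ with the barriers from $Y_\e$ which start at $-\e^{2/3}$. Let their inner edges converge to $\{f=s\}$ as $\e\to0$. By upper semicontinuity,
\begin{equation}\label{eq:mono}
u-f\le\alpha(s)\quad\text{and}\quad v+f\le\beta(s)\qquad\text{on }\{f\ge s\}.
\end{equation}
So $\alpha$ and $\beta$ are nonincreasing and $u+v$ is bounded above near $S$. This settles the case $c_*=\infty$.

Suppose that $c_*=0$ and $\limsup(u+v)=0$. Then $T=\alpha+\beta\ge0$, so $|\alpha|,|\beta|\le c_0$ for some $c_0$. We show that $\omega=w_B-w_A>0$ decays exponentially in the mean, and then that it cannot.

Fix a large $s$ and let $s'=s+2c_0+2$. By \eqref{eq:mono},
\[
\omega_1=w_*(y,z-\alpha(s))-w_A(y,z),\qquad\omega_2=w_B(y,z)-w_*(y,z+\beta(s))
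\]
are nonnegative for $z>s+c_0$, and they are supersolutions. The positive function $-\p_zw_*$ solves the linearized equation. By Harnack's inequality it is comparable to a single number $\sigma=\sigma(s)\le C$ on $S\times[s,s'+2c_0+1]$, with constants independent of $s$. At a point $y$ where the maximum $\alpha(s')$ is attained, $w_A(y,s'+\alpha(s'))\ge w_*(y,s')$. Hence
\[
\omega_1(y,s'+\alpha(s'))\le C\sigma\,(\alpha(s)-\alpha(s')).
\]
In the same way $\omega_2\le C\sigma(\beta(s)-\beta(s'))$ at some point with $z=s'-\beta(s')$. On $I=S\times[s',s'+1]$ we have $\omega\le\omega_1+\omega_2-c\sigma T(s)$. The weak Harnack inequality for $\omega_1$ and $\omega_2$ therefore gives
\[
0<\int_I\omega\le\sigma\big(C\,(T(s)-T(s'))-c\,T(s)\big).
\]
Thus $T(s')\le(1-c/C)T(s)$. So $T(s)$ decays exponentially, and so does $\int_I\omega$.

On the other hand, put $\omega=\varphi\psi$ and test \eqref{eq:weak} with $\xi=\zeta(z)^2/\psi$. The $X$-term again integrates to zero, and for $\zeta$ supported at large $z$ we find
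\[
\int\zeta^2|D\log\psi|^2\le C\int\big(\zeta'^2+\delta\zeta^2\big).
\]
Taking $\zeta=1$ on $[z_0,z]$ shows that the integral of $|D\log\psi|^2$ over $S\times[z_0,z]$ is $o(z)$. By the Cauchy--Schwarz inequality, $\int_S\log\psi(\cdot,z)=o(z)$. By Jensen's inequality this contradicts the exponential decay of $\int_I\omega$.
\end{proof}

\subsection{From overlapping horosets to a neutral surface}\label{sub:global}

\begin{Lemma}[Choice of normalization]\label{lem:top}
Let $B_0$ be a $z$-invariant past horoset, and write $(B_0)_\Sigma=\overline\Omega\times\R$ with $\Omega=\operatorname{int}\overline\Omega$. Let $u_k$ be a future sequence on $\Sigma$ which tends to $\infty$ at some point of $\Omega$. Then one of the following holds.
\begin{enumerate}
\item[(a)] Some subsequential limit of sets $\{z\le u_k-a_k\}$, $a_k\to\infty$, is the trace of a future horoset whose height satisfies $u<\infty$ on $\Omega$ and $u\not\equiv-\infty$ on $\Omega$.
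\item[(b)] Some component $S$ of $\p\Omega$ is a compact MOTS which is not confining, with $\Omega=\{t>0\}$ near $S$. Moreover, there are points $x_i\in\Omega$, converging to a point of $S$, near each of which the sequence $u_k$ is unbounded above.
\end{enumerate}
\end{Lemma}

\begin{proof}
Exhaust $\Omega$ by compact sets $D_i\subset\operatorname{int}D_{i+1}$ containing the given point, and let $a^i_k=\max_{D_i}u_k$. Pass to a subsequence along which $a_k^{i+1}-a_k^i$ converges in $[0,\infty]$ for each $i$. If these limits are finite for all $i\ge i_0$, then (a) holds with $a_k=a_k^{i_0}$.

Otherwise the limit is infinite for infinitely many $i$. For such $i$, let $x_i\in D_{i+1}$ be a limit of maximum points of $u_k$ on $D_{i+1}$. Normalizing by $a^{i+1}_k$ gives a future horoset which contains $(x_i,0)$ and misses $\operatorname{int}D_i\times\R$. Along a subsequence of $i$ we obtain a future horoset which misses $\Omega\times\R$ and contains $(x,0)$, where $x=\lim x_i\in\p\Omega$. By Lemma \ref{lem:touch}, the component $S$ of $\p\Omega$ through $x$ is a MOTS, and $\Omega=\{t>0\}$ near $S$. Suppose that $S$ is confining. For large $i$ the set $E$ of Lemma \ref{lem:confining} lies in $D_i$. That lemma, applied at $x_i$, gives $a_k^{i+1}\le a_k^i+C$ for large $k$, a contradiction.
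\end{proof}

Let $\eta,\bar\eta$ be as in Theorem \ref{thm:exceptional}, and put $P=I^-(\eta)$. Choose $p_k$ tending to the future end of $\eta$ and $q_k$ tending to the past end of $\bar\eta$. Let $v_k=d(\cdot,p_k)$ and $u_k=d(q_k,\cdot)$, extended by $-\infty$. Then $v_k\to\infty$ on $P$, and $v_k=-\infty$ outside $\overline P$. For fixed $a$ we have $B(p_k,a)\to\overline P\times\R$, so $B_0=\overline P\times\R$ is a past horoset. Let $\Omega_1$ be the interior of $\overline P\cap\Sigma$ in $\Sigma$. The set $P\cap\Sigma$ is dense in $\overline P\cap\Sigma$, by the dual of Lemma \ref{lem:basic}(ii).

\begin{Proposition}\label{prop:global}
Either $(M,g)$ splits, or some component $S$ of $\p\Omega_1$ is a neutral MOTS, with $\Omega_1=\{t>0\}$ near $S$, which is exposed by $v_k$.
\end{Proposition}

\begin{proof}
A point of $P\cap I^+(\bar\eta)$ can be moved to $\Sigma$ within this set along a timelike curve. So $u_k\to\infty$ at some point of $\Omega_1$, and Lemma \ref{lem:top} applies to $B_0$. In case (b) the surface $S$ is exposed by $v_k$, so it is neutral by Lemma \ref{lem:dichotomy}. We assume case (a) and prove that $(M,g)$ splits. We thus have a future horoset $A$ with $u<\infty$ on $\Omega_1$, and the interior $\Omega_2$ of $\overline{\{u>-\infty\}}$ meets $\Omega_1$.

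\emph{Step 1: normalizing $v_k$.} Apply the dual of Lemma \ref{lem:top} to $A^\flat$ and $v_k$. Suppose that (b) holds, for a component $S$ of $\p\Omega_2$. The points $x_i\in\Omega_2$ lie in $\overline\Omega_1$, so every collar of $S$ in $\Omega_2$ meets $\Omega_1$. If $u=\infty$ at a point of $S$, then $A^\sharp_\Sigma\subset\overline\Omega_2\times\R$ touches $S\times\R$. By Lemma \ref{lem:touch}, $u=\infty$ on such a collar, which is impossible. Hence $u<\infty$ near $S$. The dual of Lemma \ref{lem:blowup} shows that $S$ is confining in the dual sense, contrary to (b).

So (a) holds and gives a past horoset $B$ with height $v$. The interior $\Omega_3$ of $\overline{\{v>-\infty\}}$ lies in $\Omega_1$. We have reached the self-dual situation
\begin{equation}\label{eq:pair}
u<\infty\ \text{ on }\Omega_3,\qquad v<\infty\ \text{ on }\Omega_2,\qquad\Omega_2\cap\Omega_3\ne\emptyset .
\end{equation}

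\emph{Step 2: first contact.} Let $c_*$ be the supremum of all $c$ for which the interiors of $A_\Sigma-c$ and $B_\Sigma$ meet. By \eqref{eq:pair} and the ball property, $c_*\in(-\infty,\infty]$. Choose $c_j\to c_*$ and points $(x_j,z_j)$ in both interiors, with $x_j\to x$. Then $x_j\in\Omega_2\cap\Omega_3$, so $u(x_j)$ and $v(x_j)$ are finite, and
\[
-v(x_j)\le z_j\le u(x_j)-c_j .
\]
Suppose that $(M,g)$ does not split. If $c_*<\infty$, translate $A$ so that $c_*=0$. Then $A_\Sigma$ and $B_\Sigma$ have disjoint interiors. By Lemma \ref{lem:split} their intersection consists of cylinders, so $u=v=\infty$ under every common point. In either case, $u+v<c_*$ wherever both $u<\infty$ and $v<\infty$.

Suppose that $u(x_j)$ and $v(x_j)$ are bounded above. Then $c_*=0$ and the $z_j$ are bounded, so there is a common point over $x$, and $u(x)=v(x)=\infty$. Lemma \ref{lem:touch} for $A^\sharp$ and $B^\sharp$ shows that $u=\infty$ or $v=\infty$ at each point near $x$. This fails at $x_j$.

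By duality we may therefore assume that $u(x_j)\to\infty$. Then $A^\sharp_\Sigma$ and $B^\flat_\Sigma$ meet over $x$, and their interiors are disjoint by \eqref{eq:pair}. So $x$ lies on a compact connected MOTS $S$, near which $\Omega_3=\{t>0\}$. If $v=\infty$ at a point of $S$, Lemma \ref{lem:touch} for $B^\sharp$ gives $v=\infty$ on a collar containing $x_j$ for large $j$. Hence $v<\infty$ near $S$. Proposition \ref{prop:wall} now gives $\limsup_{t\downarrow0}(u+v)<c_*$. This contradicts $u(x_j)+v(x_j)\ge c_j$.
\end{proof}

\subsection{Complete light rays in the null foliation}\label{sub:kundt}

Suppose that $(M,g)$ does not split, and let $S$ be as in Proposition \ref{prop:global}. Choose $\rho_0>0$ small. By Lemma \ref{lem:neutral} for $\rho>0$, and by using $B_0$ for $\rho=0$, Lemma \ref{lem:rigid} applies to each cylinder $S_\rho\times\R$, $0\le\rho\le\rho_0$. Hence the future null normal geodesics of $S_\rho$ form an immersed totally geodesic null hypersurface in $M$. For $\rho=0$ it lies in $\p P$.

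Put $U=-\rho$. Scale the null normals $\ell$ of the leaves so that $g(\ell,\p_U)=-1$ on $\Sigma$. Let $V\ge0$ be the affine parameter along $\ell$, with $V=0$ on $\Sigma$, and keep $y\in S$ constant along the generators. On the maximal domain $\mathcal N$ of the normal exponential map, the pullback of $g$ takes the Kundt form
\begin{equation}\label{eq:kundt}
g=-2\,dU\,dV-H\,dU^2+q(\vartheta,\vartheta),\qquad\vartheta=dy+W\,dU .
\end{equation}
Here $H$ is a function and $W$ is a vector field on $S$, both depending on $(U,V)$. The metrics $q=q_U$ on $S$ do not depend on $V$, by total geodesy. Since \eqref{eq:kundt} is nondegenerate, $\mathcal N\to M$ is a local isometry. We have $\ell=\p_V=-\nabla U$. Each slice with $\tau\ge0$ pulls back to a graph of $V$ over $[-\rho_0,0]\times S$, and the part of $\mathcal N$ below it is compact.

\begin{Lemma}[Curvature]\label{lem:curv}
The field $Z=\p_VW$ does not depend on $V$, and
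\begin{equation}\label{eq:HVV}
H_{VV}\ge|Z|^2-\dv_qZ .
\end{equation}
Along a null geodesic with $\dot U>0$, put $\sigma=2\dot V+H\dot U$. Then $\sigma\ge0$ and
\begin{equation}\label{eq:geo}
\frac{d}{ds}\log\dot U\ge\tfrac12H_V\dot U-|Z|\sqrt{\sigma\dot U}.
\end{equation}
\end{Lemma}

\begin{proof}
We have $\Hess U=-\frac12\p_Vg=\beta\otimes dU+dU\otimes\beta$, where $\beta=\frac14H_V\,dU-\frac12q(Z,\vartheta)$. In particular $\Box U=0$, so $\Ric(\nabla U,\cdot)=\dv\Hess U$. Using $\beta^\sharp=-\frac14H_V\p_V-\frac12Z$, we compute
\[
\Ric(\ell,\cdot)=\mathcal L_\ell\beta-(\dv\beta)\,dU=-\tfrac12q(\p_VZ,\vartheta)+\tfrac12\big(H_{VV}-|Z|^2+\dv_qZ\big)dU .
\]
Thus $\Ric(\ell,\ell)=0$. The SEC for $\ell+\e X$ gives $\Ric(\ell,X)\ge0$ for all future timelike $X$. So $\Ric(\ell,\cdot)$ is a nonnegative multiple of $dU$, which proves the first two claims. Along a null geodesic with velocity $\dot\eta$ we have $|\vartheta(\dot\eta)|^2=\sigma\dot U$ and $\ddot U=2\beta(\dot\eta)\dot U$. This gives \eqref{eq:geo}.
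\end{proof}

\begin{Lemma}[Twisting bounds the affine parameter]\label{lem:twist}
If $Z\not\equiv0$ on the leaf $U=U_1$, then $V$ is bounded on $\mathcal N\cap\{U\ge U_3\}$ for every $U_3>U_1$.
\end{Lemma}

\begin{proof}
Write a slice as $1+V=\psi(U,y)$. All constants below are independent of the slice. Since the slice is spacelike,
\[
H+2\psi_U-2W\cdot\nabla\psi+|\nabla\psi|^2<0 .
\]
We insert $W=W|_{V=0}+VZ$ and integrate \eqref{eq:HVV} twice in $V$, to obtain
\begin{equation}\label{eq:HJ}
2\psi_U+\tfrac12\big(|Z|^2-\dv_qZ\big)\psi^2-2\psi Z\cdot\nabla\psi+|\nabla\psi|^2\le C(\psi+|\nabla\psi|).
\end{equation}
Multiply by $\psi^2$ and integrate over $S$. The two terms linear in $Z$ cancel after integration by parts. For $I(U)=\int_S\psi^3$ we get
\[
I'\le CI-c\int_S\big(|Z|^2\psi^4+|\nabla\psi^2|^2\big).
\]
Choose $U_2\in(U_1,U_3)$ such that $Z\not\equiv0$ on each leaf in $[U_1,U_2]$. There the last integral is at least $c\int\psi^4\ge cI^{4/3}$, by Poincar\'e's inequality. Hence $I(U_2)\le C$ whatever the value of $I(U_1)$, and then $I\le C$ on $[U_2,0]$.

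To pass to a pointwise bound, put $j=1/\psi$. From \eqref{eq:HJ} we get $j_U\ge|\nabla j|^2/(4j^2)-C_1$ for some $C_1$. Let $U'\ge U_3$ and $\e=j(U',y')$, and suppose that $\e<U_3-U_2$. Let $r=1/(C_1+2)$. Along a path $y(U)$ with $y(U')=y'$ and speed at most $r/\e$,
\[
\frac{dj}{dU}\ge-C_1-\frac{r^2j^2}{\e^2}.
\]
Integrating backwards gives $j\le(C_1+2)\e$ on $[U'-\e,U']$. The endpoints of such paths fill a ball of fixed radius in $S$, so $I(U'-\e)\ge c\e^{-3}$. Thus $\e\ge c$, and $\psi$ is bounded on $\{U\ge U_3\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exceptional}]
Assume that $(M,g)$ does not split, and use the notation above. Choose $x\in P\cap\Sigma$ with $-\rho_0<U(x)<0$. Join $x$ to a point of $\eta$ by a timelike curve, and continue along $\eta$. The resulting causal curve lies in $\overline P$. It lifts to $\mathcal N$ as long as $U<0$, because $U$ is nondecreasing along it and $\mathcal N$ is compact below each slice. The timelike part lies in $P$ except possibly for its endpoint, so it does not reach $U=0$ earlier.

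If $\dot U=0$ at some point of the lift of $\eta$, then $\eta$ is a generator of a leaf. It then crosses $\Sigma$ normally to a MOTS $S_\rho$ with $\lambda=0$, as claimed. Suppose instead that $\dot U>0$ throughout. If $\eta$ reached $U=0$, it would cross $\p P$ into $I^+(\p P)$, which is disjoint from $\overline P$. So $\eta$ stays in $\mathcal N$ for all $s\ge s_0$, and $U$ increases to a limit $U_*\le0$. We show that $\dot U$ is bounded below by a positive constant. This contradicts future completeness.

If $Z\equiv0$ on all leaves with $U<U_*$, then $H_{VV}\ge0$ there, so $H_V\ge-C$. By \eqref{eq:geo}, the function $\log\dot U+CU$ is nondecreasing, and we are done.

Otherwise $V\le V_1$ along $\eta$ for some constant $V_1>0$, by Lemma \ref{lem:twist}. Since $H_{VV}\ge-C$, on $\{V\le V_1\}$ we have $H_V\ge-C$ and $H\le VH_V+C$. Hence $H_V\ge H/V_1-C$. Now \eqref{eq:geo} gives
\[
\frac{d}{ds}\log\dot U\ge\frac{\sigma-2\dot V}{2V_1}-C\dot U-C\sqrt{\sigma\dot U}\ge-\frac{\dot V}{V_1}-C\dot U .
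\]
So $\log\dot U+V/V_1+CU$ is nondecreasing. Since $U$ and $V$ are bounded, $\dot U$ is again bounded below.
\end{proof}

\end{document}
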